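\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\fF}{\mathfrak F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\om}{\omega}
\newcommand{\sg}{\sigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Decay near analytic sets and extremality]{Decay near analytic sets and Diophantine extremality of invariant measures for non-conformal systems}
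\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Baker--Sprind\v zuk conjecture for invariant measures of real-analytic dynamical systems. If an analytic image of a hyperbolic equilibrium state or of a hyperbolic SRB measure gives no mass to hyperplanes, then it is strongly extremal. This holds in every dimension, with no conformality and no lower bound on the dimension of the measure. The same is true for Gibbs states of analytic repellers and of analytic iterated function systems with arbitrary overlaps.

We also treat measures with no product structure. For every analytic diffeomorphism and a prevalent analytic observable, the images of all ergodic measures of positive entropy are strongly extremal. For a rational function of the Riemann sphere, every ergodic measure of positive entropy that gives no mass to lines is strongly extremal.

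The main ingredient is a decay estimate near zero sets of analytic functions, valid for every stationary sequence of analytic contractions with integrable log-Jacobian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the mass that an invariant measure can place near a hypersurface, and what this says about the arithmetic of its typical points. A vector $y\in\R^d$ is \emph{very well multiplicatively approximable} (VWMA) if, for some $\eps>0$, there are infinitely many $q\in\Z^d$ for which some $q_0\in\Z$ satisfies
\begin{equation}\label{vwma}
|q_0+q\cdot y|\le \Pi(q)^{-1-\eps},\qquad \Pi(q):=\prod_{i=1}^d\max\{|q_i|,1\}.
\end{equation}
A measure on $\R^d$ is \emph{strongly extremal} if the VWMA vectors form a null set. Almost every point then has the smallest Diophantine exponent allowed by Dirichlet's theorem. We call a measure \emph{nonplanar} if it gives zero mass to every affine hyperplane.

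Kleinbock and Margulis \cite{KM} proved the Baker--Sprind\v zuk conjecture: the volume on a connected analytic manifold not contained in a hyperplane is strongly extremal. Kleinbock, Lindenstrauss and Weiss \cite{KLW} replaced smoothness by doubling together with power decay near hyperplanes. This raised the question of which dynamically defined measures are extremal.

Urba\'nski \cite{U} answered it for Gibbs states of finite conformal iterated function systems. Das, Fishman, Simmons and Urba\'nski \cite{DFSU1,DFSU2} introduced the weaker notion of quasi-decay. They verified it for exact dimensional measures of dimension greater than $d-1$, for Gibbs states of infinite conformal systems, for certain equilibrium states of rational functions, and for Patterson--Sullivan measures. Pawelec, Urba\'nski and Zdunik \cite{PUZ} adapted that technique from hyperplanes to spheres, and obtained the Full Thin Annuli Property for conformal iterated function systems. For self-similar and some self-affine measures, random walk methods give finer Diophantine information \cite{SW,PSS,BHZ}.

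For measures of small dimension, the decay estimates of \cite{U,DFSU2,PUZ} rest on two hypotheses. The first is conformality. It makes cylinders comparable to balls, and it keeps the pullbacks of hyperplanes and spheres in a compact family. Under a nonlinear non-conformal map both features are lost. The second hypothesis is a Gibbs-type property, called weak independence in \cite{PUZ}, which lets one repeat an estimate in every cylinder with the same constant. We remove both hypotheses for real-analytic systems.

\subsection{Classes of measures}
Let $T$ be a real-analytic diffeomorphism of a compact real-analytic manifold $X$. The unstable set $W^u(x)$ consists of the points whose backward orbits approach that of $x$ exponentially fast. The stable set $W^s(x)$ is defined in the same way with forward orbits.

An invariant measure has \emph{local product structure} if it is a countable sum of measures $\pi_*m$ of the following form:
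\begin{itemize}
\item $m$ is absolutely continuous with respect to a product $\nu^u\times\nu^s$ of probability measures on a product $Y^u\times Y^s$ of standard Borel spaces;
\item $\pi\colon Y^u\times Y^s\to X$ is Borel, maps each $Y^u\times\{s\}$ into an unstable set, and maps each $\{u\}\times Y^s$ into a stable set.
\end{itemize}
Ergodic hyperbolic SRB measures have this property, by the absolute continuity of stable holonomies \cite{L}. So do ergodic hyperbolic equilibrium states of H\"older potentials. Such a state is the image, under a H\"older coding, of an equilibrium measure on a countable Markov shift \cite{S,BO,ALP}. On each cylinder the latter is equivalent to a product of measures on the past and on the future \cite{S,LLS}.

An \emph{analytic Markov system} consists of a one-sided subshift of finite type $(\Sigma,\sg)$, a continuous map $\pi\colon\Sigma\to\R^k$, and a real-analytic map $\phi_e$ for each letter $e$. We require that $\phi_e$ be defined near $\pi(\sg[e])$, that its derivative there be invertible and of norm less than $1$, and that $\pi(\om)=\phi_{\om_1}(\pi(\sg\om))$. Analytic expanding repellers and finite analytic iterated function systems are examples. No separation condition is imposed.

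\subsection{Main results}
In the first two theorems $T\colon X\to X$ is as above. If $F$ is defined only on an open set $U\subset X$, then $F_*\mu$ means the image of $\mu|_U$.

\begin{thma}\label{A}
Let $\mu$ be an ergodic measure with local product structure, for instance a hyperbolic SRB measure or a hyperbolic equilibrium state of a H\"older potential. Let $F\colon U\to\R^d$ be real-analytic. If $F_*\mu$ is nonplanar, then it is strongly extremal.
\end{thma}

For example, take $F=(g,g^2,\dots,g^d)$, where $g$ is an analytic observable whose distribution has no atoms. Then $g(x)$ satisfies Mahler's conjecture for $\mu$-a.e.\ $x$. That is, for all $d$ and $\eps>0$, only finitely many integer polynomials $Q$ of degree at most $d$ have $|Q(g(x))|<\mathrm{height}(Q)^{-d-\eps}$.

The next theorem needs neither hyperbolicity nor product structure.

\begin{thma}\label{B}
{\rm(a)} Let $\mu$ be any ergodic measure and let $F\colon U\to\R^d$ be real-analytic. If $F$ maps almost every conditional measure of $\mu$ on unstable manifolds to a nonplanar measure, then $F_*\mu$ is strongly extremal.

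{\rm(b)} Suppose that $X\subset\R^D$ has dimension $p$. Let $F_0\colon X\to\R^d$ be real-analytic and let $q\ge p(pd+2)$. Then Lebesgue almost every polynomial map $Q\colon\R^D\to\R^d$ of degree at most $q$ has the following property: $(F_0+Q)_*\mu$ is strongly extremal for every ergodic measure $\mu$ of positive entropy.
\end{thma}

The exceptional set of polynomials in (b) does not depend on $\mu$.

\begin{thma}\label{C}
Consider an analytic Markov system, and a shift-invariant probability measure $\mu$ such that $\mu[\om\tau]\le P\mu[\om]\mu[\tau]$ for some constant $P$ and all words $\om,\tau$. Every Gibbs state of a H\"older potential qualifies. Let $F$ be a real-analytic map from a neighbourhood of $\pi(\Sigma)$ to $\R^d$. If $(F\circ\pi)_*\mu$ is nonplanar, then it is strongly extremal.
\end{thma}

\begin{thma}\label{D}
Let $R$ be a rational function of degree at least $2$, and let $\mu$ be an ergodic $R$-invariant measure of positive entropy. If $\mu$ gives no mass to straight lines, then it is strongly extremal as a measure on $\C=\R^2$.
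\end{thma}

Some special cases are within reach of earlier methods. For one-dimensional unstable manifolds, Theorem~\ref{B}(a) can be deduced from \cite{DFSU1} and the exact dimensionality of conditional measures. When all the maps in Theorem~\ref{C} are affine, one can adapt the argument of \cite{KLW}. To our knowledge, the nonlinear non-conformal statements are new in this generality, and so is Theorem~\ref{D} for arbitrary ergodic measures of dimension at most $1$.

\begin{rem}
Analyticity of $F$ cannot be replaced by smoothness. Send the point $\sum_j 2\epsilon_j3^{-j}$ of the middle-third Cantor set to $\sum_j(1+\epsilon_j)10^{-j!}$. This map is injective, extends to a $C^\infty$ function by Whitney's theorem, and takes only Liouville values.

Nor can the hypothesis on $\mu$ in Theorem~\ref{C} be replaced by ergodicity and positive entropy. A Sturmian measure $\nu$ with a sufficiently Liouville rotation number is ergodic for the doubling map, has no atoms, and is carried by Liouville numbers. Then $\mathrm{Leb}\times\nu$ is ergodic for the doubling map of the square, has positive entropy and is nonplanar. It is not extremal.
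\end{rem}

All four theorems come from one statement about lattices, Theorem~\ref{t:main}. Its proof has two parts.

Section~\ref{s:decay} proves the decay estimate. As in \cite{KLW,U} and \cite[\S3.3]{PUZ}, compactness gives a definite chance of escaping a hypersurface, and this is repeated over many scales. As in \cite{DFSU1}, we allow subexponential losses. The new step is to replace the compact family of spheres by a cocycle of compact operators on holomorphic functions, taken modulo those that vanish on the conditional measure. Krull's intersection theorem shows that the relevant Lyapunov exponents of this cocycle are finite.

Section~\ref{s:lattice} turns decay into non-divergence of lattices. We run the flag argument of \cite{KM} along a filtration, so that no doubling property is needed. The formulation through convex polygons follows Breuillard and de Saxc\'e \cite{BdS,dS}, and extends the inheritance principle of Kleinbock \cite{K}. The applications are in Section~\ref{s:appl}.

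\section{The Decay Property}\label{s:decay}

\subsection{Stationary Analytic Systems: Short Preliminaries}
Let $\B(s)\subset\C^k$ be the open ball of radius $s$ about the origin. A holomorphic map is called \emph{real} if it sends real points to real points. Let $\mathcal C$ be the set of real holomorphic maps $\B(2)\to\B(1/2)$. By Cauchy's estimate they are $\frac12$-Lipschitz on $\B(1)$.

\begin{dfn}\label{d:system}
A \emph{stationary analytic system} consists of
\begin{itemize}
\item an invertible measure-preserving map $\sg$ of a standard probability space $(\Omega,\PP)$;
\item a $\sigma$-algebra $\fF_0$ such that $\fF_n:=\sg^{-n}\fF_0$ increases with $n$;
\item an $\fF_1$-measurable map $\om\mapsto\phi_\om\in\mathcal C$.
\end{itemize}
We put
\[
\Phi_n=\Phi_{n,\om}:=\phi_\om\circ\phi_{\sg\om}\circ\dots\circ\phi_{\sg^{n-1}\om},\qquad x=x(\om):=\lim_{n\to\infty}\Phi_n(0),
\]
and we require that $\log|\det D\phi_\om(x(\sg\om))|$ be integrable. Ergodicity is not assumed.
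\end{dfn}

Let $\nu_\om$ be the conditional law of $x$ given $\fF_0$, and let $S_\om\subset\R^k$ be its support. The map $\Phi_n$ is $\fF_n$-measurable, and $x(\om)=\Phi_n(x(\sg^n\om))$. Hence the conditional law of $x$ given $\fF_n$ is $(\Phi_n)_*\nu_{\sg^n\om}$, with support
\[
K_n=K_n(\om):=\Phi_n(S_{\sg^n\om}).
\]
Almost surely $x\in K_{n+1}\subset K_n$ for all $n$, and $\phi_\om(S_{\sg\om})\subset S_\om$. Also $\diam K_n\le2^{-n}$.

Let $H$ be the real Hilbert space of real holomorphic functions on $\B(1)$ that are square integrable for normalized volume. Fix $C_0\ge1$ such that $|h|\le C_0\|h\|$ and $|Dh|\le C_0\|h\|$ on the closure of $\B(1/2)$, for all $h\in H$.

Let $N_\om\subset H$ be the subspace of functions that vanish on $S_\om$, and let $\Pi_\om$ be the orthogonal projection onto $N_\om^\perp$. This projection is $\fF_0$-measurable. Indeed, it is the strong limit of $A_\om(A_\om+1/j)^{-1}$, where $A_\om$ is the operator of the quadratic form $\int h^2d\nu_\om$. Define the $\fF_n$-measurable seminorms
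\[
\|h\|_n:=\|\Pi_{\sg^n\om}(h\circ\Phi_n)\|.
\]
We call $\Pi_{\sg^n\om}(h\circ\Phi_n)$ the \emph{representative} of $h$ at time $n$. Among the functions that agree with $h\circ\Phi_n$ on $S_{\sg^n\om}$, it has the least norm. In particular, $\|h\|_n=0$ if and only if $h$ vanishes on $K_n$.

For a finite-dimensional subspace $\cF\subset H$, the subspaces $\{h\in\cF:\|h\|_n=0\}$ increase with $n$. Let $\cF_0$ be their union, and let $n_0=n_0(\om,\cF)$ be the first time at which it is reached.

\subsection{The Decay Property holds for all Stationary Analytic Systems}
The main result of this section says that a function chosen at time $n$ is very unlikely to be much smaller at $x$ than its norm at that time.

\begin{thm}\label{t:decay}
Let $\cF=\cF(\om)$ be an $\fF_0$-measurable finite-dimensional subspace of $H$. Suppose that for every integer $M$ we are given a list of pairs $(n,h)$, whose length is bounded by a polynomial in $M$. Here $n\le M$ is an integer and $h$ is an $\fF_n$-measurable random element of $\cF$. Then almost surely, for every $\gamma>0$ and all large $M$, every pair in the $M$th list with $n\ge n_0$ satisfies
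\[
|h(x)|\ge e^{-\gamma M}\|h\|_n .
\]
\end{thm}

The proof uses three lemmas. Each holds for all $\om$ in a set of full measure that does not depend on $h$ or $\cF$.

\begin{lem}\label{l:basic}
For $h\in H$, $n\ge0$ and $m\ge1$ we have:
\begin{enumerate}
\item[(a)] $\sup_{K_n}|h|\le C_0\|h\|_n$ and $\|h\|_{n+m}\le C_0\|h\|_n$;
\item[(b)] the oscillation of $h$ on $K_{n+m}$ is at most $C_02^{1-m}\|h\|_n$;
\item[(c)] $\|h\|_{n+m}\le|h(x)|+C_02^{1-m}\|h\|_n$.
\end{enumerate}
\end{lem}

\begin{lem}\label{l:krull}
For every finite-dimensional $\cF\subset H$ there are $c>0$ and $\chi_0<\infty$ such that
\[
\|h\|_n\ge ce^{-\chi_0n}\dist(h,\cF_0)\qquad\text{for all }h\in\cF,\ n\ge0.
\]
\end{lem}

\begin{lem}\label{l:reg}
For every finite-dimensional $\cF\subset H$ there is $\chi<\infty$ such that, for every $\eps>0$ and all large $M$,
\[
\|h\|_{n+m}\ge e^{-\chi m-\eps M}\|h\|_n\qquad\text{whenever }h\in\cF,\ n_0\le n\le n+m\le M.
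\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:basic}]
Let $g$ be the representative of $h$ at time $n$, and put $\Psi=\Phi_{m,\sg^n\om}$. Then $g\circ\Psi$ agrees with $h\circ\Phi_{n+m}$ on $S_{\sg^{n+m}\om}$. Hence $\|h\|_{n+m}\le\sup_{\B(1)}|g\circ\Psi|$. The set $\Psi(\B(1))$ lies in $\B(1/2)$ and has diameter at most $2^{1-m}$. It contains the point $x(\sg^n\om)$, at which $g$ equals $h(x)$. All the claims now follow from the choice of $C_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:krull}]
Let $\mathcal O$ be the Noetherian local ring of real-analytic germs at $x$, and let $\mathfrak m$ be its maximal ideal. The germs that vanish on $K_n$ for all large $n$ form an ideal $I$, and $\cF\cap I=\cF_0$. By Krull's intersection theorem, $\bigcap_l(I+\mathfrak m^{l+1})=I$. Since $\cF$ is finite-dimensional, there is $l$ with $\cF\cap(I+\mathfrak m^{l+1})=\cF_0$. Write $j^l$ for the $l$-jet at $x$. We get $c_1>0$ such that
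\begin{equation}\label{jet}
\dist(j^lh,\,j^lI)\ge c_1\dist(h,\cF_0)\qquad(h\in\cF).
\end{equation}

Let $g$ be the representative of $h$ at time $n$. Let $\Phi_n^{-1}$ be the germ of the local inverse that takes $x$ to $x(\sg^n\om)$. For $n'\ge n$ we have $K_{n'}(\om)=\Phi_n(K_{n'-n}(\sg^n\om))$. The sets $K_{n'-n}(\sg^n\om)$ lie in $S_{\sg^n\om}$ and shrink to $x(\sg^n\om)$. Therefore $h-g\circ\Phi_n^{-1}\in I$, and the left side of \eqref{jet} is at most $|j^l(g\circ\Phi_n^{-1})|$.

On the closure of $\B(1/2)$, the derivatives up to order $l$ of maps in $\mathcal C$ are uniformly bounded. So composition with a local inverse of $\phi\in\mathcal C$ acts on $l$-jets with norm at most $C|\det D\phi|^{-C}$, where $C$ depends only on $k$ and $l$. The $l$-jet of $g$ is bounded by a constant times $\|g\|$. It follows that
\[
|j^l(g\circ\Phi_n^{-1})|\le C'\|h\|_n\prod_{i=0}^{n-1}C\big|\det D\phi_{\sg^i\om}(x(\sg^{i+1}\om))\big|^{-C}.
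\]
By Birkhoff's theorem the product grows at most exponentially.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:reg}]
Put $L_\om h=\Pi_{\sg\om}(h\circ\phi_\om)$. This operator is compact by Montel's theorem. Composition with $\phi_\om$ maps $N_\om$ into $N_{\sg\om}$. So the product $L^n_\om=L_{\sg^{n-1}\om}\cdots L_\om$ sends $h$ to its representative at time $n$. In particular $\|L^n_\om h\|=\|h\|_n$ and $\|L_\om^n\|\le C_0$.

We use Ruelle's multiplicative ergodic theorem \cite[\S2]{R2} in the following form. Consider a bounded measurable cocycle of compact operators on a separable Hilbert space. Then, for almost every $\om$, every vector has an exact exponential growth rate in $[-\infty,\infty)$. We apply this to all exterior powers of $L$.

We may assume $\cF\ne\cF_0$. Let $h_1,\dots,h_j$ be a basis of a complement of $\cF_0$ in $\cF$, and put $v_n=\|L^n_\om h_1\wedge\dots\wedge L^n_\om h_j\|$. The sequence $\frac1n\log v_n$ converges, and its limit is finite by Lemma~\ref{l:krull}. Let $\chi$ be the absolute value of the limit. For large $M$ and $n_0\le n\le n+m\le M$ we then have
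\[
v_{n+m}/v_n\ge e^{-\chi m-\eps M/2}.
\]
This ratio is the product of the $j$ singular values of $L^m_{\sg^n\om}$ on $L^n_\om\cF$. Each of them is at most $C_0$. So the smallest is at least $C_0^{-j}v_{n+m}/v_n$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:decay}]
It is enough to treat one $\gamma\in(0,1)$. Fix an integer $\chi\ge1$ and a number $\beta\in(0,1)$, and put
\[
\theta=(C_0e^{2\chi})^{-4},\qquad w=\lfloor\gamma M/(4\chi)\rfloor.
\]
Let $\mathcal K\subset H$ be the compact set of real holomorphic functions on $\B(2)$ that are bounded by $C_0$. Define
\[
b(\om):=\inf\Big\{\int g^2\,d\nu_\om:\ g\in\mathcal K,\ \|\Pi_\om g\|>\theta/2\Big\},
\]
with $b=1$ if the set is empty. This function is $\fF_0$-measurable. It is positive by compactness, because $\int g^2d\nu_\om=0$ only if $\Pi_\om g=0$.

Let $G_M$ be the event that both of the following hold:
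\begin{enumerate}
\item[(i)] $\|g\|_{i+m}\ge e^{-\chi m-\gamma M/8}\|g\|_i$ for all $g\in\cF$ and $n_0\le i\le i+m\le2M$;
\item[(ii)] among any $w$ consecutive integers $i\in[1,2M]$, at least $3w/4$ satisfy $b(\sg^i\om)\ge\beta$.
\end{enumerate}
By Lemma~\ref{l:reg} and Birkhoff's theorem, almost every $\om$ lies in $G_M$ for all large $M$, provided that first $\chi$ and then $1/\beta$ are chosen to be large enough integers. By the Borel--Cantelli lemma it is now enough to prove, for each single pair $(n,h)$ and all large $M$, that
\begin{equation}\label{goal}
\PP\big(G_M\cap\{n\ge n_0\}\cap\{|h(x)|<e^{-\gamma M}\|h\|_n\}\big)\le Ce^{-\alpha M}.
\end{equation}
Here $C$ and $\alpha>0$ may depend on $\gamma,\chi,\beta$, but not on the pair.

Call a time $i\in(n,n+w]$ \emph{good} if $\|h\|_i\ge\theta\|h\|_{i-1}>0$ and $b(\sg^i\om)\ge\beta$. This is an $\fF_i$-measurable condition. Suppose that $i$ is good, and let $g$ be the representative of $h$ at time $i-1$. The function $g\circ\phi_{\sg^{i-1}\om}/\|g\|$ belongs to $\mathcal K$, and its image under $\Pi_{\sg^i\om}$ has norm at least $\theta$. Hence
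\[
\mathbb E\big(h(x)^2\mid\fF_i\big)\ge\beta\|h\|_{i-1}^2 .
\]
Also $|h(x)|\le C_0\|h\|_{i-1}$. With $c=\sqrt\beta/4$ and $\rho=\beta/(2C_0^2)$, it follows that
\[
\PP\big(|h(x)|\ge2c\|h\|_{i-1}\mid\fF_i\big)\ge\rho .
\]
Fix $m\ge1$ with $C_02^{-m}\le c$, and define the $\fF_{i+m}$-measurable event
\[
A_i:=\Big\{i\text{ is good and }\inf_{K_{i+m}}|h|\ge c\|h\|_{i-1}\Big\}.
\]
By Lemma~\ref{l:basic}(b), $\PP(A_i\mid\fF_i)\ge\rho$ whenever $i$ is good.

Now suppose that the event in \eqref{goal} occurs and that $M$ is large. By (i), we have $\|h\|_i\ge e^{-\gamma M/2}\|h\|_n>0$ for $n\le i\le n+w$. Since $x\in K_{i+m}$ and $|h(x)|<e^{-\gamma M}\|h\|_n$, none of the events $A_i$ occurs.

On the other hand, there are many good times. The $w$ ratios $\|h\|_i/\|h\|_{i-1}$ are at most $C_0$, and by (i) their product is at least $e^{-2\chi w}$. By the choice of $\theta$, at most $w/4$ of them are less than $\theta$. Together with (ii), this gives at least $w/2$ good times. Some residue class modulo $m$ contains at least $w/(2m)$ of them.

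For a fixed residue class, consider the product over its times $i\in(n,n+w]$ of the factors
\[
\mathbf 1_{A_i^c}\,(1-\rho)^{-\mathbf 1\{i\text{ is good}\}}.
\]
Each factor has conditional expectation at most $1$ given $\fF_i$, and the earlier factors are $\fF_i$-measurable. So the product has expectation at most $1$. By Markov's inequality, the probability in \eqref{goal} is at most $m(1-\rho)^{w/(2m)}$.
\end{proof}

\section{Non-divergence of Lattices}\label{s:lattice}

\subsection{Polygons of Lattices: Short Preliminaries}
For $t\in\R^r$ put $a_t=\operatorname{diag}(e^{t_1},\dots,e^{t_r})$ and $|t|=\max_i|t_i|$. All subspaces of $\R^r$ in this section are rational. If $V$ has dimension $j$, let $w_V\in\bigwedge^j\Z^r$ be the exterior product of a basis of $V\cap\Z^r$. For $g\in\mathrm{GL}_r(\R)$ put $|V|_g=|(\bigwedge^jg)w_V|$. This is the covolume of $g(V\cap\Z^r)$, and $|\{0\}|_g=1$. We use the classical inequality (see \cite{G})
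\begin{equation}\label{submod}
|V\cap W|_g\,|V+W|_g\le|V|_g\,|W|_g .
\end{equation}

For a nonempty bounded set $\cY\subset\SL_r(\R)$, let $P_\cY(t,\cdot)$ be the largest convex function on $\{0,\dots,r\}$ such that
\[
P_\cY(t,\dim V)\le\log\sup_{g\in\cY}|V|_{a_tg}\qquad\text{for all }V.
\]
It is Lipschitz in $t$, it vanishes at $0$, and it increases with $\cY$. We write $P_g$ for $P_{\{g\}}$. Every nonzero vector of $a_tg\Z^r$ has length at least $e^{P_g(t,1)}$.

\begin{dfn}
A matrix $g\in\cY$ is \emph{typical for $\cY$} if $P_\cY(t,j)-P_g(t,j)=o(|t|)$ as $|t|\to\infty$, for every $j$.
\end{dfn}

Up to a bounded error, $P_\cY$ depends only on the linear relations that the minors satisfy on $\cY$. So for a typical matrix these relations determine the first-order asymptotics of all its diagonal trajectories.

\subsection{Almost Every Point of a Stationary Analytic System is Typical}

\begin{thm}\label{t:main}
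Consider a stationary analytic system. Let $G=G_\om\colon\B(1)\to\SL_r(\C)$ be a bounded real holomorphic map that depends $\fF_0$-measurably on $\om$. Then almost surely $G(x)$ is typical for $G(K_n)$ for all large $n$.
\end{thm}

\begin{proof}
Let $\cF\subset H$ be spanned by the minors of $G$. Fix $t\in\Z^r$, and put $N=|t|$ and $M=3rN$. For a subspace $V$ of dimension $j$, the coordinates of $(\bigwedge^ja_tG)w_V$ belong to $\cF$. Let $\|V\|_n$ be the Euclidean norm of the vector of their seminorms $\|\cdot\|_n$, and write $|V|=|V|_{a_tG(x)}$. Fix a starting time $n_1\le N$, and put $P=P_{G(K_{n_1})}(t,\cdot)$. This function is $\fF_{n_1}$-measurable.

\smallskip
\emph{Step 1: an adapted flag.} Start with the flag $\{0\}$. At each time $n=n_1,\dots,M$, do the following for as long as possible. Take the first subspace $W$, in a fixed enumeration, that is not in the flag, is comparable under inclusion with all its members, and satisfies
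\begin{equation}\label{barrier}
\|W\|_n<C_0^{-1}e^{P(\dim W)},
\end{equation}
and add it to the flag. At most one subspace of each dimension is ever added, and the flag at time $n$ is $\fF_n$-measurable.

By Lemma~\ref{l:basic}(a) and the definition of $P$, nothing is added at time $n_1$. A subspace added at a later time $n$ was comparable with the flag at the end of time $n-1$. So it did not satisfy \eqref{barrier} at time $n-1$.

For each $t,n_1,n$ and $j$, put in the $M$th list all pairs $(n,h)$ where $h$ is a coordinate of $(\bigwedge^ja_tG)w_V$, with $V$ the $j$-dimensional subspace added at time $n$. If there is no such subspace, take $h=0$. The list has polynomial length, so Theorem~\ref{t:decay} applies. From now on $\om$ lies in the resulting set of full measure, $n_1\ge n_0$ and $\gamma>0$ are fixed, and $N$ is large.

\smallskip
\emph{Step 2: subspaces comparable with the flag.} Let $\{0\}=V_0\subset\dots\subset V_l$ be the final flag, and put $j_i=\dim V_i$. Suppose that $V_i$ was added at time $n$. Lemma~\ref{l:basic}(a) and \eqref{barrier} give
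\begin{equation}\label{upper}
\log|V_i|\le P(j_i),
\end{equation}
and this also holds for $i=0$. Theorem~\ref{t:decay} and Lemma~\ref{l:reg} give
\[
|V_i|\ge e^{-\gamma M}\|V_i\|_n\ge e^{-\chi-2\gamma M}\|V_i\|_{n-1}\ge e^{P(j_i)-3\gamma M}.
\]

For any $W$ we have $\|W\|_0\le C_\om e^{rN}|w_W|$ and $|W|\ge C_\om^{-1}e^{-rN}|w_W|$. Since $2^{-M}e^{2rN}=(e^2/8)^{rN}\to0$, Lemma~\ref{l:basic}(c) yields $\|W\|_M\le2|W|$. If $W$ is comparable with the final flag and is not in it, then \eqref{barrier} fails at time $M$. Altogether, every $W$ comparable with all the $V_i$ satisfies
\begin{equation}\label{lower}
\log|W|\ge P(\dim W)-3\gamma M .
\end{equation}

\smallskip
\emph{Step 3: arbitrary subspaces.} Put $V_{l+1}=\R^r$, and let $W$ be any subspace. For $0\le i\le l$, the subspace $W_i=V_i+(W\cap V_{i+1})$ lies between $V_i$ and $V_{i+1}$. Write $\dim W_i=j_i+k_i$, so that $\sum_ik_i=\dim W$. Apply \eqref{submod} to $V_i$ and $W\cap V_{i+1}$, and then use \eqref{upper} and \eqref{lower}:
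\begin{align*}
\log|W\cap V_{i+1}|-\log|W\cap V_i|&\ge\log|W_i|-\log|V_i|\\
&\ge P(j_i+k_i)-P(j_i)-3\gamma M .
\end{align*}
Sum over $i$. The differences of $P$ add up to a sum of $\dim W$ distinct increments $P(j+1)-P(j)$. By convexity this sum is at least $P(\dim W)$. Hence $\log|W|\ge P(\dim W)-3(r+1)\gamma M$.

Thus $P_{G(x)}(t,\cdot)\ge P-9r(r+1)\gamma|t|$ for all large $t\in\Z^r$. We also have $P_{G(x)}(t,\cdot)\le P$, because $x\in K_{n_1}$. Since $\gamma$ is arbitrary and the polygons are Lipschitz in $t$, the theorem follows.
\end{proof}

\subsection{Two Properties of Typical Matrices}
For $y\in\R^d$, let $u_y\in\SL_{d+1}(\R)$ be the map $(q_0,q)\mapsto(q_0+q\cdot y,q)$. Our first lemma is the reduction used in \cite{KM}.

\begin{lem}\label{l:dani}
Let $Y\subset\R^d$ be bounded and not contained in an affine hyperplane. If $y\in Y$ and $u_y$ is typical for $\cY=\{u_z:z\in Y\}$, then $y$ is not VWMA.
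\end{lem}

\begin{proof}
Take $t=(\sum_is_i,-s_1,\dots,-s_d)$ with all $s_i\ge0$, and index the coordinates by $0,\dots,d$. Let $V\neq\{0\}$ and write $w_V=\sum_Iw_Ie_I$. If $0\in I$, then the $e_I$-coordinate of $u_zw_V$ is
\[
w_I+\sum_{i\notin I}\pm w_{(I\cup\{i\})\setminus\{0\}}\,z_i ,
\]
and $a_t$ multiplies it by $\exp\sum_{i\notin I}s_i\ge1$. Every coefficient of $w_V$ occurs in one of these affine functions. So one of them is nonzero, and it has integer coefficients. The supremum of its modulus on $Y$ is at least a constant $c(Y)\in(0,1]$. Hence $P_\cY(t,\cdot)\ge\log c(Y)$. By typicality, all nonzero vectors of $a_tu_y\Z^{d+1}$ have length at least $e^{-o(|t|)}$.

Suppose that \eqref{vwma} holds. Put $\kappa=\eps\log\Pi(q)/(d+1)$ and $s_i=\kappa+\log\max\{|q_i|,1\}$. All coordinates of $a_tu_y(q_0,q)$ then have modulus at most $e^{-\kappa}$, and $|t|$ is a fixed multiple of $\kappa$. So \eqref{vwma} can hold for only finitely many $q$.
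\end{proof}

For $0<j<r$ put $\Delta_g(t,j)=P_g(t,j-1)+P_g(t,j+1)-2P_g(t,j)$. If this number is positive, then some $j$-dimensional subspace $V=V_g(t,j)$ has $\log|V|_{a_tg}=P_g(t,j)$. By \eqref{submod} and convexity, every other $j$-dimensional subspace $W$ satisfies
\begin{equation}\label{gap}
\log|W|_{a_tg}\ge P_g(t,j)+\Delta_g(t,j).
\end{equation}

Write $g\approx g'$ if the following two conditions hold:
\begin{itemize}
\item $P_g-P_{g'}=o(|t|)$;
\item for every $\eps>0$ and all large $t$, we have $V_g(t,j)=V_{g'}(t,j)$ whenever $\Delta_g(t,j)\ge\eps|t|$.
\end{itemize}
The first condition gives $\Delta_g-\Delta_{g'}=o(|t|)$, so $\approx$ is an equivalence relation. It is Borel.

\begin{lem}\label{l:equiv}
{\rm(a)} If $g$ and $g'$ are typical for the same set $\cY$, then $g\approx g'$.

{\rm(b)} If $\cY$ is a finite subset of one equivalence class, then every $g\in\cY$ is typical for $\cY$.
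\end{lem}

\begin{proof}
(a) The first condition is clear. Suppose that $\Delta_g(t,j)\ge\eps|t|$ and that $t$ is large. Then $P_\cY(t,\cdot)$ also has a positive second difference at $j$. So $P_\cY(t,j)=\log\sup_{\cY}|V|_{a_t\cdot}$ for some $j$-dimensional $V$. This gives $\log|V|_{a_tg}\le P_g(t,j)+o(|t|)$, and $V=V_g(t,j)$ by \eqref{gap}. In the same way $V=V_{g'}(t,j)$.

(b) Fix $\eps>0$ and let $t$ be large. If $\Delta_g(t,j)\ge\eps|t|$, then the same subspace $V_g(t,j)$ is the minimizer for all members of $\cY$. Hence $P_\cY(t,j)\le P_g(t,j)+o(|t|)$. At $j=0$ and $j=r$ the two polygons agree. Between two consecutive such values of $j$, the function $P_\cY$ lies below its chord, and $P_g$ lies within $r^2\eps|t|$ of its chord. So $0\le P_\cY-P_g\le r^2\eps|t|+o(|t|)$.
\end{proof}

\section{Applications and Examples: Strong Extremality}\label{s:appl}

\subsection{Analytic Repellers and Iterated Function Systems}

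\begin{proof}[Proof of Theorem~\ref{C}]
Choose $s>0$ and $\lambda<1$ such that each $\phi_e$ is holomorphic and $\lambda$-Lipschitz on the complex ball of radius $3s$ about every point of $\pi(\sg[e])$. Take $s$ so small that $F$ extends to a bounded holomorphic map on the complex $s$-neighbourhood of $\pi(\Sigma)$. Choose $m$ such that $3\lambda^m<1/4$ and $\diam\pi[\tau]<s/4$ for all words $\tau$ of length $m$. For each such word with nonempty cylinder, pick $c_\tau\in\pi[\tau]$ and put $\vartheta_\tau(v)=c_\tau+sv$.

Extend $\mu$ to the two-sided shift, and take $\sg^m$ as the base map. Let $\fF_0$ be generated by the letters $\om_i$ with $i\le m$. With $\tau=\om_1\dots\om_m$ and $\tau'=\om_{m+1}\dots\om_{2m}$, put
\[
\phi_\om=\vartheta_\tau^{-1}\circ\phi_{\om_1}\circ\dots\circ\phi_{\om_m}\circ\vartheta_{\tau'} .
\]
This map belongs to $\mathcal C$, and its Jacobian at the relevant point is bounded away from zero. We have obtained a stationary analytic system with $\vartheta_\tau(x(\om))=\pi(\om)$.

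By the hypothesis on $\mu$, the conditional law of $(\om_i)_{i\ge1}$ given $(\om_i)_{i\le0}$ is at most $P\mu$. After conditioning on finitely many further letters it remains absolutely continuous with respect to $\mu$. So every set $\vartheta_\tau(K_n)$ has positive $\pi_*\mu$-measure, and its image under $F$ is not contained in a hyperplane. Now apply Theorem~\ref{t:main} to $G=u_{F\circ\vartheta_\tau}$, and then apply Lemma~\ref{l:dani}.
\end{proof}

\subsection{Analytic Diffeomorphisms}
Let $\mu$ be an ergodic measure for $T\colon X\to X$. If it has no positive Lyapunov exponent, then $W^u(x)=\{x\}$ almost everywhere, and Proposition~\ref{p:diffeo} below is trivial with $K_n^u(x)=\{x\}$. So assume that there are $k\ge1$ positive exponents, counted with multiplicity. Fix $\lambda>0$ smaller than all of them. Extend $T^{\pm1}$ holomorphically to a complex neighbourhood $X_\C$ of $X$. We use two standard results.

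The first is the unstable manifold theorem in its analytic form \cite[\S\S5--6]{R1}. There are sets $\Lambda$ of measure arbitrarily close to $1$, each with constants $\rho>0$ and $L\ge1$, as follows. For $z\in\Lambda$ there is a real holomorphic $L$-bi-Lipschitz embedding $\psi_z\colon\B(\rho)\to X_\C$, measurable in $z$, with $\psi_z(0)=z$ and such that:
\begin{enumerate}
\item[(U1)] $\dist(T^{-j}y,T^{-j}y')\le Le^{-\lambda j}\dist(y,y')$ for $y,y'\in\psi_z(\B(\rho))$ and $j\ge0$;
\item[(U2)] if $\dist(T^{-j}y,T^{-j}z)\le L^{-1}e^{-\lambda j}$ for all $j\ge0$, then $y\in\psi_z(\B(\rho))$.
\end{enumerate}

The second is the existence of a measurable partition $\xi$ subordinate to the unstable manifolds \cite{LS,LY}. For almost every $x$, the atom $\xi(x)$ is a relatively compact neighbourhood of $x$ in $W^u(x)$. The partitions $\xi_n=T^{-n}\xi$ become finer as $n$ grows. Moreover $H_\mu(\xi_1\mid\xi)=h_\mu(T)$, by \cite[Corollary~5.3]{LY}.

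Let $K^u_n(x)$ be the support of the conditional measure of $\mu$ on $\xi_n(x)$. Then $T^jK^u_n(x)=K^u_{n-j}(T^jx)$ almost everywhere.

\begin{prop}\label{p:diffeo}
Let $G\colon U\to\SL_r(\R)$ be real-analytic. Then, for $\mu$-a.e.\ $x\in U$, the matrix $G(x)$ is typical for $G(K_n^u(x))$ for all large $n$.
\end{prop}

\begin{proof}
For an atom $C$ put $D(C)=\sup_{j\ge0}e^{\lambda j}\diam T^{-j}C$. This is finite almost everywhere, and $D(\xi_n(x))\le e^{-\lambda n}D(\xi(T^nx))$. So $D(\xi_n(x))\to0$ in measure.

Fix $\Lambda$, and fix $\eta>0$ with $10L\eta<\min\{\rho,1\}$. Replace $\xi$ by $\xi_n$ with $n$ large. Then the union $A$ of the atoms $C$ that meet $\Lambda$ and have $D(C)\le\eta$ contains all of $\Lambda$ except for a set of arbitrarily small measure. For each such atom choose measurably a point $z(C)\in C\cap\Lambda$, and put
\[
\vartheta_C(v)=\psi_{z(C)}(5L\eta v),\qquad v\in\B(2).
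\]
By (U2), a point $y$ lies in $\vartheta_C(\B(1/2))$ as soon as
\begin{equation}\label{inchart}
\dist(T^{-j}y,T^{-j}z(C))\le2\eta e^{-\lambda j}\qquad\text{for all }j\ge0.
\end{equation}
This applies in particular to every $y\in C$.

Choose $m$ with $15L^3e^{-\lambda m}\le1$. Let $\sg=T^{\tau}$ be the $m$th iterate of the first return map to $A$. Then $\tau\ge m$, and $\tau$ is integrable by Kac's lemma. Take $\Omega=A$, and let $\fF_0$ be given by $\xi$. Since $A$ is a union of atoms and $\xi$ is increasing, the atom of $\sg^{-1}\xi$ at $\om$ is $\xi_{\tau(\om)}(\om)$. So the $\sigma$-algebras $\fF_n$ increase, and $\tau$ is $\fF_1$-measurable. Put
\[
\phi_\om=\vartheta_{\xi(\om)}^{-1}\circ T^{-\tau(\om)}\circ\vartheta_{\xi(\sg\om)} .
\]
If $y\in\vartheta_{\xi(\sg\om)}(\B(2))$, then $\dist(y,\sg\om)\le15L^2\eta$. By (U1),
\[
\dist(T^{-j-\tau}y,T^{-j}\om)\le\eta e^{-\lambda j}\qquad(j\ge0).
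\]
Hence $T^{-\tau}y$ satisfies \eqref{inchart} for $C=\xi(\om)$. So $\phi_\om$ is well defined and belongs to $\mathcal C$. At real points, the inverse of $D\phi_\om$ has norm at most $L^2\|DT\|_\infty^{\tau}$, which gives the integrability condition.

We have obtained a stationary analytic system with $\vartheta_{\xi(\om)}(x(\om))=\om$. The chart $\vartheta_{\xi(\om)}$ maps the sets $K_n(\om)$ onto a subsequence of the sets $K^u_n(\om)$. Apply Theorem~\ref{t:main} to $G\circ\vartheta_C$ on the atoms where this map extends to a bounded holomorphic map of $\B(1)$, and to the constant identity matrix on the others. Typicality for $G(K^u_n)$ implies typicality for $G(K^u_{n+1})$, since the polygons are monotone in the set. Finally let $\mu(\Lambda)\to1$ and $\eta\to0$. This covers almost every point of $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Put $G=u_F$. By Proposition~\ref{p:diffeo}, there is a Borel set $Z$ of full measure in $U$ with the following properties. For $x\in Z$, the matrix $G(x)$ is typical for $G(K_n^u(x))$ for all large $n$, and every atom $\xi_n(x)$ is a neighbourhood of $x$ in the manifold $W^u(x)$. So, for each $n$, an unstable set meets $Z$ in only countably many atoms of $\xi_n$. By Lemma~\ref{l:equiv}(a), $G$ maps the intersection of $Z$ with any unstable set into countably many classes of $\approx$. Applying this to $T^{-1}$ and shrinking $Z$, we may assume the same for stable sets.

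We now use a Hopf-type argument. Take one summand $\pi_*m$ of $\mu$. Let $E\subset\pi^{-1}(Z)$ be the set on which the density of $m$ with respect to $\nu^u\times\nu^s$ is positive. Call two points of $E$ equivalent if their images under $G\circ\pi$ are equivalent. Every horizontal section and every vertical section of $E$ meets only countably many classes. Hence, for almost every $(u,s)\in E$, the class of $(u,s)$ has positive $\nu^u$-measure in its horizontal section and positive $\nu^s$-measure in its vertical section. By Fubini's theorem, the class of almost every point of $E$ has positive product measure. It therefore has positive $m$-measure.

Thus, for $\mu$-a.e.\ $x\in U$, the set $\{z\in U:G(z)\approx G(x)\}$ has positive $\mu$-measure. Since $F_*\mu$ is nonplanar, this set contains $d+1$ points whose images under $F$ are affinely independent. Let $Y$ consist of these images together with $F(x)$. By Lemma~\ref{l:equiv}(b), $u_{F(x)}$ is typical for $\{u_y:y\in Y\}$. By Lemma~\ref{l:dani}, $F(x)$ is not VWMA.
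\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $B$ be the set of points $x\in U$ for which $F(K_n^u(x))$ lies in a hyperplane for all large $n$. By Proposition~\ref{p:diffeo} and Lemma~\ref{l:dani}, $F_*\mu$ is strongly extremal if $\mu(B)=0$. This proves (a).

For (b), let $F=F_0+Q$. Suppose that $\mu(B)>0$ for some ergodic measure $\mu$ of positive entropy. By Birkhoff's theorem, the conditional measure of $\xi_n(x)$ inside $\xi(x)$ is $e^{-nh_\mu(T)+o(n)}$. So the conditional measures have no atoms, and the compact sets $K_n^u(x)$ are infinite.

By recurrence there are a generic non-periodic point $x$ and times $0=n_1<\dots<n_p$ such that $T^{n_i}x\in B$ for every $i$. So there are unit vectors $v_i\in\R^d$ and real numbers $c_i$ such that, for large $n$, all the functions $v_i\cdot F\circ T^{n_i}-c_i$ vanish on $K^u_n(x)$. Their common zero set is analytic, and it has non-isolated points arbitrarily near $x$. By the curve selection lemma it contains a regular analytic arc $\zeta$ for which the points $T^{n_i}\zeta(0)$ are distinct. Put $l=pd+1$. Then
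\begin{equation}\label{jets}
j^l_0\big(v_i\cdot(F_0+Q)\circ T^{n_i}\circ\zeta-c_i\big)=0,\qquad i=1,\dots,p .
\end{equation}
This condition does not involve $\mu$. We show that almost no $Q$ satisfies it.

Fix the times $n_i$ and a chart from a countable atlas, and parametrize $\zeta$ by one of the coordinates. The $l$-jet of $\zeta$, the vectors $v_i$ and the numbers $c_i$ then range over a manifold of dimension $p+(p-1)l+pd$. For fixed values of these data, \eqref{jets} is a system of $p(l+1)$ affine equations in $Q$.

These equations are independent. To see this, choose a linear form on $\R^D$ that separates the points $T^{n_i}\zeta(0)$ and has nonzero derivative along each of the arcs $T^{n_i}\zeta$. Hermite interpolation in this form gives scalar polynomials of degree less than $p(l+1)\le q$ with arbitrary $l$-jets along the $p$ arcs. Multiplying them by the vectors $v_i$, we can prescribe each of the jets in \eqref{jets} separately.

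Let $J$ be the dimension of the space of polynomial maps $Q$. The solutions of \eqref{jets}, with all the data varying, form a manifold of dimension
\[
J+p+(p-1)l+pd-p(l+1)=J-1 .
\]
Its projection to the space of polynomial maps has measure zero. There are only countably many choices of times, chart and coordinate, so (b) follows.
\end{proof}

\subsection{Rational Functions of the Riemann Sphere}

\begin{proof}[Proof of Theorem~\ref{D}]
The measure $\mu$ has no atoms. By Ruelle's inequality its Lyapunov exponent is positive, so $\log|R'|$ is integrable. Pass to the natural extension, whose points are orbits $\om=(z_i)_{i\in\Z}$. By \cite[Chapter~11]{PU}, there are $\lambda>0$ and sets $\Lambda$ of measure arbitrarily close to $1$, each with constants $\rho$ and $L$, as follows. For $\om\in\Lambda$, the branches of $R^{-n}$ that take $z_0$ to $z_{-n}$ are univalent on the spherical disc of radius $\rho$ about $z_0$. Their spherical derivatives there are at most $Le^{-\lambda n}$.

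Write $D(c,s)$ for a Euclidean disc. Almost all of $\Lambda$ is covered by countably many sets $A=\Lambda\cap\{z_0\in D(c,s/4)\}$ of positive measure. Since almost no point is periodic, we may take the discs so small that the return time $\tau$ to $A$ is larger than any prescribed constant. Let $\sg$ be the first return map to $A$. Then the branch of $R^{-\tau(\om)}$ that takes $z_\tau$ to $z_0$ maps $D(c,3s)$ into $D(c,s/2)$.

Let $f$ be this branch in the coordinate $(z-c)/s$. Complexify it as a map of $\R^2$, by letting it act on $(z,w)=(v_1+iv_2,v_1-iv_2)$ as $(f(z),\overline{f(\bar w)})$. This gives a map $\phi_\om\in\mathcal C$. Call $(\tau(\om),\phi_\om)$ the symbol of $\om$, and let $\fF_0$ be generated by the symbols of $\sg^j\om$ for $j<0$. The integrability condition follows from Kac's formula. We have obtained a stationary analytic system in which $x(\om)$ is the coordinate of $z_0$. From now on we regard the sets $K_n$ as subsets of $\C$.

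We claim that the sets $K_n$ are infinite. The return time is integrable, and for each value of $\tau$ there are at most $(\deg R)^\tau$ symbols. So the partition into symbols has finite entropy. It is generating, so its conditional entropy $h$ given $\fF_0$ equals the entropy of $\sg$. This is positive by Abramov's formula. The past symbols together with $z_0$ determine $\om$, and hence the future symbols. Therefore $\nu_\om(\{x(\om)\})$ is at most the conditional probability of the next $n$ symbols, which is $e^{-nh+o(n)}$. So $\nu_\om$ has no atoms, and the claim follows.

Let $B$ be the set of $\om\in A$ for which $K_n(\om)$ lies in a line $\ell(\om)$ for all large $n$. By Theorem~\ref{t:main} and Lemma~\ref{l:dani}, it is enough to show that $B$ is null. Since $z_0\in\ell(\om)$ and $\mu$ gives no mass to lines, it suffices to show that $\ell(\om)$ takes essentially only countably many values.

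Suppose first that $R$ is M\"obius conjugate to $z^{\pm\deg R}$. Then $\mu$ is carried by a circle or a line. Since $K_n$ is infinite, $\ell(\om)$ can only be that line.

Otherwise $R^N$ has at least three critical points for every $N\ge2$. Indeed, if $R^2$ had only two, they would form a totally invariant set. So $R^N$ has at least two critical points in $\C$.

Almost every $\om\in B$ returns to $B$. Hence some iterate $R^N$ with $N\ge2$ maps an infinite compact subset of $\ell=\ell(\om)$ into a line $\ell'$. Let $\iota$ and $\iota'$ be the reflections in $\ell$ and $\ell'$. By the identity theorem, $R^N\circ\iota=\iota'\circ R^N$. So $\iota$ permutes the finite critical points of $R^N$. A reflection is determined by the images of two points. Thus only finitely many lines $\ell$ are possible for each $N$, and only countably many in all.
\end{proof}

\end{document}
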